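\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theoremmain}{Theorem}
\renewcommand{\thetheoremmain}{\Alph{theoremmain}}
\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1.}\ }

\begin{document}
\title[Torus fibrations and Novikov's problem]{Counting torus fibrations and the measure of chaotic directions in Novikov's problem}
\author{Claude}
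\date{Autonomous unpublished manuscript}

\begin{abstract}
In a uniform magnetic field, an electron in a metal follows the level curves of a triply periodic function on the planes orthogonal to the field.
Novikov conjectured that for a generic function, the directions which produce chaotic trajectories have measure zero.
We prove this for almost every smooth function, and for almost every even one, with no restriction on the genus of the level surfaces.
On almost every individual level surface, the chaotic directions have zero length.
Both results come from a theorem on polyhedra, which is proved by counting flat torus fibrations of the $3$-torus and thickening each of them to a set of definite volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}

\head{Electrons}
Let $f$ be a smooth function on $\T^3=\R^3/\Z^3$, viewed also as a periodic function on $\R^3$, and let $B\in\R^3$ be nonzero.
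Novikov \cite{Nov} asked for the asymptotic behavior of the curves in which a level surface $\{f=c\}$ meets the planes orthogonal to $B$.
These are the semiclassical trajectories of an electron with dispersion law $f$ in the magnetic field $B$.
In physical applications $f$ is usually even.

\head{Chaotic directions}
Zorich \cite{Zor} and Dynnikov \cite{Dyn97} showed that unbounded trajectories typically stay in straight strips, and Dynnikov also constructed examples in which they do not.
Call $B$ \emph{totally irrational} if its coordinates are linearly independent over $\Q$.
We say that $(f,c,B)$ is \emph{chaotic} if $B$ is totally irrational and, for some plane $\Pi\perp B$, the set $\Pi\cap\{f=c\}$ has a component which is free of critical points of $f|_\Pi$ and lies in no strip of finite width.
The direction of $B$ is \emph{chaotic for $f$} if this happens for some $c$.

\head{The conjecture}
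For generic $f$, Dynnikov \cite{Dyn99} described a dense family of open ``stability zones'' in the sphere of directions.
The chaotic directions lie in the complement, which is in general a fractal.
Novikov's conjecture is that for generic $f$ they have measure zero, and more precisely Hausdorff dimension less than $2$; see \cite{MN,DL}.
This paper is about the measure statement.

\head{Fibrations}
A primitive vector $l\in\Z^3$ defines a fibration of $\T^3$ by flat tori of area $|l|$.
On K3 surfaces, Filip \cite{Fil} studied the directions admitting a torus fibration by identifying them with primitive lattice vectors, and then comparing their number with the volume of a thickening.
Our argument makes a similar comparison in the opposite direction.
Fibrations of $\T^3$ are easy to count, and we turn the count into a lower bound for the volume of a set on which a given chaotic behavior is destroyed.

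\subsection{Results}\label{ssec:results}

Let $\cT$ be a linear triangulation of $\R^3$ lifted from a triangulation of $\T^3$.
Let $N$ be a periodic subcomplex which is a $3$-manifold with boundary $\Sigma$.
A \emph{parameter} is a real function $H$ on the vertices of $\cT$ such that
\[
H(a+\lambda)=H(a)+B\cdot\lambda\qquad(\lambda\in\Z^3)
\]
for some $B\in\R^3$, called its \emph{period}.
Parameters form a vector space, with coordinates $B$ and one height for each orbit of vertices.
In the \emph{symmetric case} we require that $x\mapsto -x$ preserve $\cT$ and $N$, that its fixed points in $\T^3$ be vertices not on $\Sigma/\Z^3$, and that parameters be odd.
There is then one height coordinate for each pair of distinct orbits $\pm a$.
In either case $d$ denotes the dimension of the space of parameters.

Fix a linear function which is nonconstant on every edge, and which has only extrema and simple saddles as critical points on $\Sigma$.
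Let $\cK$ be the cone over a small open ball around it.
Any $H\in\cK$ becomes the linear function $B\cdot x$ after a small periodic motion of the vertices along $B$, and we always regard it in this way.
We call $H$ \emph{chaotic} if $B$ is totally irrational and some component of a level set of $H|_\Sigma$ lies in no strip.

\begin{theoremmain}\label{thm:A}
Every chaotic parameter in $\cK$ satisfies a nontrivial homogeneous linear equation with integer coefficients.
The set of chaotic parameters has zero $(d-1)$-dimensional Hausdorff measure.
The same holds in the symmetric case.
\end{theoremmain}

The first assertion goes back to Dynnikov.
It says that chaos has codimension at least one.
This does not suffice for the conjecture, because the level $c$ supplies one free parameter.
The second assertion closes that gap.

Let $(\varphi_k)$ be the real trigonometric basis of functions on $\T^3$.
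A \emph{random function} is a series
\[
f=f_0+\sum_k a_k\varphi_k
\]
in which $f_0$ is a fixed smooth function, the $a_k$ are independent with absolutely continuous laws, and the sum converges almost surely in $C^\infty$.
For a \emph{random even function}, take $f_0$ even and use only cosines.

\begin{theoremmain}\label{thm:B}
Let $f$ be a random function or a random even function.
Almost surely, the directions which are chaotic for $f$ have Lebesgue measure zero in the sphere.
\end{theoremmain}

\begin{theoremmain}\label{thm:C}
With $f$ as above, almost surely the following holds for almost every $c$.
The directions of those $B$ for which $(f,c,B)$ is chaotic have zero $1$-dimensional Hausdorff measure.
\end{theoremmain}

\head{Genericity}
The function $f_0$ is arbitrary and the coefficients may decay as fast as we like.
Thus the conclusions hold on a prevalent, and in particular dense, set of smooth functions.
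They also hold for random real-analytic functions.

\subsection{Proofs of Theorem \ref{thm:B} and Theorem \ref{thm:C}}

We assume Theorem~\ref{thm:A}, in the smooth form given in \S\ref{ssec:smooth}.

A \emph{tangency} of $(f,c,B)$ is a point $s$ with $f(s)=c$ which is critical for the restriction of $f$ to the plane $s+B^\perp$.
Its height is $B\cdot s$.
It is \emph{ordinary} if $\nabla f(s)\ne0$ and the restriction is Morse at $s$.
It is \emph{special} in either of two cases:
\begin{enumerate}
\item $\nabla f(s)\neq0$ and the restriction has a singularity $\pm x_1^2+x_2^3$;
\item $\nabla f(s)=0$ and both $f$ and its restriction are Morse at $s$.
\end{enumerate}

Call a set of triples \emph{negligible} if it is covered by countably many Souslin sets $Z$ with the following property.
For some space $V$ spanned by finitely many $\varphi_k$, the intersection of $Z$ with each slice $(f+V)\times\R\times\R^3$ has zero Hausdorff measure in dimension $\dim V+3$.

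\head{Chaotic triples are negligible}
Trigonometric polynomials realize arbitrary finite jets at finitely many points of $\T^3$.
So a condition of codimension at least $3k+2$ on a triple and $k$ distinct points can be met only for a negligible set of triples.
In the even case this applies to points which are distinct up to sign and not fixed.
At the eight fixed points the gradient vanishes, while the value and the Hessian are arbitrary, and this leads to the same counts.

A tangency which is neither ordinary nor special imposes two conditions in excess of the freedom in its position.
A special tangency imposes one.
If a chaotic triple has only ordinary and special tangencies, then Lemma~\ref{lem:special} gives a linear equation on the heights of the ordinary ones, which is one further condition.
Hence the chaotic triples with a non-ordinary tangency are negligible.

Now consider a triple with only ordinary tangencies $s_1,\dots,s_k$, listed up to translation, and also up to sign in the even case.
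Their heights $h_i$ are smooth functions of nearby triples.
If $\nabla f(s_i)=\nu_iB$, then the derivative of $h_i$ in the direction of a function $\varphi$ is $-\varphi(s_i)/\nu_i$.
For large $V$, the map $(f,c,B)\mapsto(B,h_1,\dots,h_k)$ is therefore a submersion on all nearby slices.
By Proposition~\ref{prop:smooth} it sends chaotic triples into a countable union of null subsets of hyperplanes.
Countably many such neighborhoods suffice, which proves the claim.

\head{Conclusion}
In each slice, the image of $Z$ under the map forgetting $c$ is Lebesgue null in $(f+V)\times\R^3$.
Conditionally on the remaining coefficients, the law of $f$ on $f+V$ is absolutely continuous.
Fubini's theorem gives Theorem~\ref{thm:B}.

By Eilenberg's inequality \cite[2.10.25]{Fed}, for almost every $(f,c)$ the fiber of $Z$ in $\R^3$ has zero $2$-dimensional measure.
Chaos is unaffected by scaling $B$, so Theorem~\ref{thm:C} follows. \qed

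\subsection{Analogies}

The table lists some parallels with \cite{Fil}.

\begin{center}
\begin{tabular}{ll}
\toprule
\textbf{K3 surfaces}&\textbf{Plane sections}\\
\midrule
Twistor sphere&Directions of the field\\
Special Lagrangian fibration&Flat torus fibration of $\T^3$\\
Primitive isotropic vector&Primitive vector $l\in\Z^3$\\
Volume of a fiber&$|l|$\\
Equidistribution, exponent $20$&Equidistribution, exponent $3$\\
Thickening in a Lie group&Thickening by spanning trees\\
Wavefront lemma&Lemma~\ref{lem:wave}\\
\bottomrule
\end{tabular}
\end{center}

Here equidistribution is elementary and the work lies in the thickening.
There are about $Q^3$ fibrations of area about $Q$, so each must account for an area $Q^{-3}$ on the sphere.
A trajectory in a fiber can have length $Q$, and a direct perturbation argument then controls only an area $Q^{-4}$.
We recover the missing factor by choosing a basis of $\Z^3$ adapted to the trajectories, and by moving the heights of the saddles along with the direction.

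\subsection{Remarks and References}

Surveys of Novikov's problem are \cite{DL,DMN}.
To our knowledge, the measure statement was previously available only for special families.
De Leo and Dynnikov \cite{DD} proved it for the regular skew polyhedron $\{4,6\,|\,4\}$.
There the chaotic set is described by the Rauzy gasket, whose dimension is less than $2$ by Avila, Hubert and Skripchenko \cite{AHS}.
The case of centrally symmetric surfaces of genus three was announced by Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko.
These works rest on explicit renormalization algorithms, which we do not use.

The topological facts in Section~\ref{sec:background}, in particular the Euler characteristic relation and the need for genus at least three, are versions of results of Dynnikov \cite{Dyn97,Dyn99}.
The observation that in a rational direction a lone saddle borders closed trajectories is from \cite{Zor}.
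Integer points were used to compute volumes of spaces of flat surfaces by Zorich \cite{Zor02}.
The wavefront lemma in its original setting is due to Eskin and McMullen \cite{EM}.

\head{Further work}
We do not prove the conjectured bound on Hausdorff dimension.
Our argument moves the heights of the saddles independently, so it does not treat a prescribed function, or trigonometric polynomials of a prescribed degree.

\head{Paper Outline}
Section~\ref{sec:background} describes the closed trajectories and passes from polyhedra to smooth surfaces.
Section~\ref{sec:counting} proves Theorem~\ref{thm:A}, assuming a thickening statement.
That statement is proved in Section~\ref{sec:thick}.

\section{Background on plane sections}\label{sec:background}

\subsection{Basic definitions}

We keep the notation of \S\ref{ssec:results}.
A vertex $a$ of $\Sigma$ is an extremum, a regular vertex or a simple saddle according as $H-H(a)$ changes sign $0$, $2$ or $4$ times on its link in $\Sigma$.
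Each edge $e$ has a lower endpoint $e^-$ and an upper endpoint $e^+$.
None of this depends on $H\in\cK$.
A \emph{contour} is a component of a level set of $H|_\Sigma$ which contains no vertex.
Contours lie in $\R^3$, so a closed contour bounds a disc in its plane.

\head{Bands}
An \emph{itinerary} is a cyclic sequence $\gamma=(e_1,\dots,e_n)$ of distinct edges of $\Sigma$ in which consecutive edges are sides of a common triangle of $\Sigma$.
Its \emph{width} is
\[
w_\gamma(H)=\min_jH(e_j^+)-\max_jH(e_j^-).
\]
This is a concave function of $H$.
If $w_\gamma(H)>0$ we call $\gamma$ a \emph{band} of $H$.
The closed contours following $\gamma$ then sweep out an open annulus, and every closed contour arises in this way.
The vertices attaining the minimum and the maximum are the \emph{top} and \emph{bottom} vertices of the band.
Set $\epsilon_\gamma=1$ if $N$ lies just inside these contours, and $\epsilon_\gamma=-1$ otherwise.
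This sign is constant on the convex set where $w_\gamma>0$.

Bands are counted modulo $\Z^3$.
If $e^+$ is a top vertex for an edge $e$ of a band, then the band is that of the contours crossing $e$ just below $e^+$.
So the number of bands of any $H$ is at most the number of edges of $\Sigma/\Z^3$.

\head{Euler characteristic}
Define the linear form
\[
\chi(H)=\sum_{\sigma}(-1)^{\dim\sigma-1}\Big(\max_\sigma H-\min_\sigma H\Big)
\]
on $\cK$, where $\sigma$ runs over the orbits of simplices of $N$.

\begin{lemma}\label{lem:euler}
We have $\chi(H)=\sum\epsilon_\gamma w_\gamma(H)$, summed over the bands of $H$.
The height of a saddle has coefficient $\pm1$ in $\chi$, or $\pm2$ in the symmetric case.
\end{lemma}

\begin{proof}
Intersect $N$ with a level plane and a ball of radius $R$.
Up to $O(R)$, the Euler characteristic of the result is the alternating count of the cells of the section.
Up to $O(R)$ it is also the signed count of the closed contours in the ball.
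Integrate over the height, divide by the volume of the ball, and let $R\to\infty$.
This gives the identity.

The coefficient of $H(a)$ is the drop in the Euler characteristic of the section as the plane rises through $a$.
At a simple saddle this is $\pm1$.
In the symmetric case $-a$ has the opposite coefficient and the opposite height.
\end{proof}

\subsection{Free saddles}

Fix a chaotic parameter $p$.
A saddle is \emph{free} if it is not a top or bottom vertex of any band of $p$.
Choose a top vertex $a_\gamma^+$ and a bottom vertex $a_\gamma^-$ for each band of $p$, and set
\begin{equation}\label{eq:chip}
\chi_p(H)=\chi(H)-\sum_{\gamma\text{ band of }p}\epsilon_\gamma\big(H(a_\gamma^+)-H(a_\gamma^-)\big).
\end{equation}
This form has integer coefficients and vanishes at $p$.
The height of each free saddle has coefficient $\pm1$, or $\pm2$ in the symmetric case.

From each band in $\Sigma/\Z^3$ remove an open subannulus of contours, centered at the middle height, whose boundary planes contain no vertex.
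Call the remaining components \emph{pieces}.
For a piece $S$, let $\widehat S$ be the closed oriented surface obtained by capping its boundary circles.
We map the caps to the flat discs bounded by those circles, obtaining a map $\widehat S\to\T^3$.
The \emph{rank} of $S$ is the rank of the image of $H_1(\widehat S)$ in $\Z^3$.

\begin{lemma}\label{lem:genus}
Some piece $S$ has rank $3$, and for this piece $\widehat S$ has genus at least $3$.
\end{lemma}

\begin{proof}
An unbounded component of a level set lies in a connected lift of a piece $S$.
If the rank is at most $2$, this lift stays within bounded distance of a rational plane.
Since $B$ is totally irrational, the component then lies in a strip.
So some $S$ has rank $3$.

The caps meet $S$ only in closed contours, which are parallel to $\partial S$.
A loop in $S$ can be homotoped away from these contours and then pushed off $\Sigma$.
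Hence it has zero intersection with $[\widehat S]\in H_2(\T^3)$.
As the rank is $3$, we get $[\widehat S]=0$.
Therefore $H^1(\T^3;\R)$ pulls back to a $3$-dimensional isotropic subspace of $H^1(\widehat S;\R)$.
\end{proof}

Call $p$ \emph{typical} if it does not satisfy two independent homogeneous linear equations with integer coefficients.

\begin{proposition}\label{prop:free}
Let $p$ be chaotic and typical.
Every band of $p$ has a unique top vertex and a unique bottom vertex, and there are at least four orbits of free saddles.

If there are exactly four, they lie in a piece $S$ of rank $3$ and genus $3$.
This piece has no extrema, and its other saddles correspond bijectively to its boundary circles, as the end vertices of the adjacent bands.
\end{proposition}

\begin{proof}
Call a vertex of $\Sigma$ \emph{tied} if another vertex of $\Sigma$ has the same height.
Take $S$ as in Lemma~\ref{lem:genus}.
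Let it have genus $g$, $b$ boundary circles, $e$ extrema, $s_1$ saddles which are free or tied, and $s_2$ other saddles.
Each of the latter is the only vertex at one end of a band, and so accounts for its own boundary circle.
Thus $s_2\le b$, and the index formula on $\widehat S$ gives
\begin{equation}\label{eq:index}
4\le 2g-2=s_1+s_2-b-e\le s_1.
\end{equation}
If there are no ties, all the assertions follow.

A tie is an integer equation, involving two different orbits since $B$ is totally irrational.
By typicality, at most two orbits are then tied, or at most four in the symmetric case.
There is no untied free saddle, since $\chi_p=0$ would be a second, independent equation.
So $s_1=4$, all tied orbits are saddles in $S$, and equality holds in \eqref{eq:index}.
A band ending at a tied vertex would give an extra boundary circle.
Hence the four tied saddles are free, and the assertions follow again.
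\end{proof}

\subsection{Smooth surfaces}\label{ssec:smooth}

This subsection uses Theorem~\ref{thm:A} and is not used in its proof.
In the even case all constructions are made equivariantly.

\begin{proposition}\label{prop:smooth}
Suppose that $(f_0,c_0,B_0)$ has only ordinary tangencies.
Let $h=(h_1,\dots,h_k)$ be their heights, as functions of the triple.
There is a set $E\subset\R^{3+k}$, contained in a countable union of null subsets of rational hyperplanes, such that $(B,h)\in E$ for all nearby chaotic triples.
\end{proposition}

\begin{proof}
Near a tangency $s$, choose affine coordinates $(x_1,x_2,t)$ centered at $s$, with $t$ the height above $s$, in which the surface is the graph of
\[
g(x)=\epsilon_1x_1^2+\epsilon_2x_2^2+O(|x|^3),\qquad\epsilon_i=\pm1.
\]
The field $\epsilon_1x_1\partial_1+\epsilon_2x_2\partial_2$ increases $g$ for small $x\neq0$.
With suitable signs, these fields extend to a periodic field $X$, tangent to the planes, such that $Xf_0>0$ on the surface away from the tangencies.
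Fix a small box around each tangency, thin in the $t$ direction, and take $\delta$ much smaller than the boxes.

Approximate the surface in the $C^1$ sense by a periodic polyhedron.
Replace the part over $|x_1|+|x_2|\le\delta$ by the cone from $s$ over its boundary.
For an extremum, $X$ is radial and hence transverse to this cone away from $s$.
For a saddle the same is true, because the gradient of the cone is within $o(\delta)$ of that of $\delta(\epsilon_1|x_1|+\epsilon_2|x_2|)$.
So at every point except the apexes, $X$ is transverse to all faces and points to the same side.
The only critical points of the height are therefore the apexes, and they are extrema and simple saddles.
Extend the polyhedron to a triangulation $\cT$, subdivide, and perturb the other vertices so that no edge is horizontal.
We are now in the setting of Theorem~\ref{thm:A}.

For a nearby triple, move the apexes to its tangencies and adjust $X$ accordingly.
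Give the other vertices arbitrary heights $h'$ in a fixed small open box $D$.
Outside smaller boxes around the tangencies, the polyhedron and $\{f=c\}$ are close and both transverse to $X$.
Short trajectories of $X$ therefore match their sections, plane by plane.
Inside the box of a saddle, both surfaces are graphs with a single critical point, at the same height.
Their sections pair the four exits in one way below that height and in the other way above it, and form a cross at that height.
Near an extremum all components are bounded.
So the unbounded components for the two surfaces correspond, at bounded distance from each other.

Let $E$ be the set of $(B,h)$ for which the parameter $(B,h,h')$ is chaotic for all $h'\in D$.
We have shown that nearby chaotic triples map to $E$.
For $(B,h)\in E$, Theorem~\ref{thm:A} covers $\{(B,h)\}\times D$ by countably many rational hyperplanes.
One of them contains this entire set, so its equation involves only $(B,h)$.
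Finally, $E$ is null in every hyperplane, since otherwise $E\times D$ would have positive $(d-1)$-dimensional measure.
\end{proof}

\begin{lemma}\label{lem:special}
Suppose that a chaotic triple has only ordinary and special tangencies.
Then the heights of the ordinary ones satisfy $\sum n_ih_i=B\cdot\lambda$ for some $\lambda\in\Z^3$ and integers $n_i$, not all zero.
\end{lemma}

\begin{proof}
The tangencies are isolated, and we remove the special ones.
Let $\beta$ be a cutoff function equal to $1$ near such a point, and let $\varepsilon>0$ be small.
We use local coordinates in which the planes are the level sets of $t$.
In the first case the surface is $t=\pm x_1^2+x_2^3$, and we add $\varepsilon\beta x_2$ to the right side.
In the second case the Morse lemma with parameters gives $f-c=\pm x_1^2\pm x_2^2\pm t^2$, and we replace $t^2$ by $t^2+\varepsilon\beta$.

No tangencies are created, and every nonsingular arc crossing the chart keeps its endpoints.
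The new triple is thus chaotic, and Proposition~\ref{prop:smooth} gives a nontrivial equation.
It involves some $h_i$ because $B$ is totally irrational.
\end{proof}

\section{Counting}\label{sec:counting}

\subsection{Statements}

\head{Setup}
Fix a typical chaotic parameter $p_*$.
Write $\chi_*=\chi_{p_*}$ for the form \eqref{eq:chip} and put $\cH=\ker\chi_*$.
By Proposition~\ref{prop:free} this is a rational hyperplane through $p_*$, and the period map $\cH\to\R^3$ is onto.
The bands of $p_*$ are called \emph{old}, and all other itineraries \emph{new}.
On a small conical neighborhood $\cU\subset\cK$ of $p_*$, the old bands persist with the same unique top and bottom vertices.
Lemma~\ref{lem:euler} gives
\begin{equation}\label{eq:new}
\chi_*(H)=\sum_{\gamma\text{ new band of }H}\epsilon_\gamma w_\gamma(H)\qquad(H\in\cU).
\end{equation}

\begin{theorem}\label{thm:density}
The parameters in $\cH$ which have a new band form a set of positive lower density at $p_*$.
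\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The parameters which are not typical lie in countably many rational subspaces of codimension two.
Group the typical chaotic ones according to their finite set of bands and their hyperplane $\cH$.
There are countably many groups.
By Theorem~\ref{thm:density}, no member of a group is a density point of that group in $\cH$.
Each group is therefore null, by the Lebesgue density theorem.
\end{proof}

\head{Proof sketch}
A definite proportion of the parameters with primitive integral period have a new band.
The parameters sharing a given band form a convex set.
We show that this set is thick with respect to the lattice of periods, so its volume is at least a constant times the number of integral parameters in it.
Since these sets have bounded overlap, equidistribution of primitive vectors gives the theorem.

\subsection{Rational parameters}

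Let $n$ be the number of vertices of $\Sigma/\Z^3$.
Put $\kappa=1/(4n^2)$ and fix an even integer $M\ge4/\kappa$.
A parameter $H\in\cH\cap\cU$ with primitive period $l\in\Z^3$ is \emph{separated} if:
\begin{enumerate}
\item for vertices $a,b$ of $\Sigma$, the difference $H(a)-H(b)$ is at distance at least $\kappa$ from $\Z$, unless this difference is constant on the fibers of $\cH\to\R^3$;
\item no vertex of $\cT$ lies on a plane $\Pi_k=\{H=(k+\tfrac12)/M\}$, $k\in\Z$.
\end{enumerate}

For distinct orbits, the exception in (1) means that the height part of $\chi_*$ is proportional to that of $H(a)-H(b)$.
By Proposition~\ref{prop:free} this occurs only in the symmetric case, when the free saddles are exactly $\pm a,\pm b$.
Then $H(a)-H(b)\in\frac12\Z$.
In all cases, therefore, every band of a separated parameter has width at least $\kappa$.

Put $\Lambda=\{\lambda\in\Z^3:l\cdot\lambda=0\}$.
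The quotients of the level planes by $\Lambda$ are the fibers of the fibration defined by $l$.
Each contour projects to a simple closed curve in a fiber.
This curve is null-homologous if the contour is closed, and has a primitive class in $\Lambda$ otherwise.
Disjoint curves of the second kind have the same class up to sign.

\begin{proposition}\label{prop:newband}
There is a nonzero class $l_0\in(\Z/2)^3$ such that every separated parameter with period $l\equiv l_0\pmod 2$ has a new band.
\end{proposition}

\begin{proof}
Suppose that $H$ is separated and has no new band.
Let $a$ be a free saddle, and let $\Gamma$ be the component through $a$ of the section of $\Sigma/\Z^3$ by the fiber.
No contour adjacent to $\Gamma$ is closed, since all vertices on $\Gamma$ are free saddles and its band would be new.

If $a$ is the only vertex on $\Gamma$, there are three adjacent contours.
Two of them lie in the same fiber, so the class of the third is $\pm v\pm v$ for a primitive $v$.
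This is not primitive, a contradiction.
It remains to treat the symmetric case in which the free saddles are $\pm a,\pm b$ and $\Gamma$ contains $a$ and $b$.

\emph{The involution.}
Let $S$ be the piece from Proposition~\ref{prop:free}.
The map $x\mapsto-x$ induces a free, orientation-reversing involution $\iota$ of $\widehat S$.
Both of its eigenspaces on $H_1(\widehat S;\Q)$ have dimension $3$.
The map to $H_1(\T^3;\Q)$ has rank $3$ and kills the $+1$ eigenspace, so it is injective on the $-1$ eigenspace.

Let $P$ be a regular neighborhood of $\Gamma$ in $\widehat S$.
It has Euler characteristic $-2$.
Each saddle of $S$ which is not free only adds or removes an old closed contour, and that contour bounds a disc in $\widehat S$.
Thus the complement of $P\cup\iota P$ consists of annuli, each swept out by non-closed contours of a fixed class, apart from these discs.
No annulus is $\iota$-invariant.
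Indeed, $\iota$ would preserve its middle contour and negate its class, and so would have a fixed point.

If $P$ had two boundary circles, the annulus rising from $P$ to $\iota P$ would be invariant.
So $P$ is a sphere with four holes, and there are four annuli, with cores $c_1,\iota c_1,c_2,\iota c_2$.
The only relation among their homology classes is $\partial P=0$.
The cycle $\partial P$ is $\iota$-invariant, since $\iota$ reverses orientation and exchanges the two sides.
Hence $c_1-\iota c_1$ and $c_2-\iota c_2$ are independent, and so are the classes of $c_1$ and $c_2$ in $\Lambda$.

\emph{Parity.}
Contours with independent classes cannot lie in the same fiber.
The heights $\pm H(a)$ cut $\R/\Z$ into two symmetric arcs.
It follows that the annuli of $c_1,\iota c_1$ each cover one arc once, and those of $c_2,\iota c_2$ each cover the other arc once.
The graph $\Gamma$ carries two independent classes, so its complement in the fiber consists of discs and $H_1(\Gamma)\to\Lambda$ is onto.
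A loop passing once over both arcs has $l$-degree $1$.
Therefore $\pi_1(\widehat S)\to\Z^3$ is onto.

The quotient $S'=\widehat S/\iota$ is nonorientable with Euler characteristic $-2$, and $\pi_1(S')$ surjects onto the group of maps $x\mapsto\pm x+\lambda$.
So the $4$-dimensional space $H^1(S';\Z/2)$ is spanned by the orientation class $w$ and the classes $x_m:(\pm,\lambda)\mapsto m\cdot\lambda\bmod2$.
The class $x_l$ counts crossings with the level $\frac12$.
It is thus dual to the image of $c_1$ or of $c_2$, which is a two-sided curve, and so $x_l^2=0$.

The surface $S'$ and these classes do not depend on $H\in\cU$.
If the proposition failed, we would have $x_m^2=0$ for all $m$.
Also $w^2=0$, as the Euler characteristic is even.
Then all squares in $H^1(S';\Z/2)$ vanish, which is impossible on a nonorientable surface.
\end{proof}

\subsection{The count}

From now on the constants $C$ may depend on $\cT$, $N$ and $p_*$, but not on the numbers $r,L,Q$ introduced below.
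A parameter as in Proposition~\ref{prop:newband} will be called \emph{good}.

\head{Equidistribution}
Write Lebesgue measure on $\cH$ as $dB\,dh$, with $dh$ the measure on the fibers of the period map.
For large $Q$ set
\[
\mu_Q=Q^{-3}\sum_{l\in\Z^3}\big(dh\text{ on the fiber over }l/Q\big).
\]
These measures converge weakly to Lebesgue measure.
By M\"obius inversion, the vectors $l/Q$ with $l$ primitive and $l\equiv l_0$ equidistribute with density $1/(7\zeta(3))$.
On each fiber, $Q$ times a nonconstant affine function equidistributes modulo $1$, uniformly in its constant term.
So condition (1) discards asymptotically a proportion at most $2\kappa n^2=\frac12$, and condition (2) discards a null set.
For every bounded open $U\subset\cH\cap\cU$ we obtain
\begin{equation}\label{eq:equi}
\liminf_{Q\to\infty}\mu_Q\{p\in U:Qp\text{ is good}\}\ge\frac{\Vol U}{14\,\zeta(3)}.
\end{equation}

\head{Cells}
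For small $r>0$ define the convex open sets
\begin{align*}
\cO_r&=\{tp:\ p\in\cH,\ |p-p_*|<r,\ 1<t<2\},\\
\cO'_r&=\{tp:\ p\in\cH,\ |p-p_*|<2r,\ \tfrac12<t<3\}.
\end{align*}
They lie in $\cU$ and their volumes are comparable.
To a new itinerary $\gamma$ attach the convex open \emph{cell}
\[
\cC_\gamma=\{p\in\cO'_r:w_\gamma(p)>0\}.
\]

Fix a finite set of vertices meeting every orbit, symmetric in the symmetric case.
Let $A$ bound their height differences on all the $\cO'_r$.
Say that $p\in\cO_r$ with period $B$ is \emph{$L$-dense} if every point of $[-A,A]$ is at distance less than $r$ from some $B\cdot\lambda$ with $\lambda\in\Z^3$ and $|\lambda|\le L$.
This is an open condition, and almost every $p$ satisfies it for large $L$.
Choose $L=L(r)$ so that it holds on at least half of $\cO_r$.

\begin{proposition}[Thickening]\label{prop:thick}
There is $\theta\in(0,1)$ such that the following holds for all small $r$ and all $Q\ge Q_0(r)$.
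Let $p\in\cO_r$ be $L$-dense, with $H=Qp$ good.
Let $\gamma$ be a widest new band of $H$, and suppose that $w_\gamma(p)\le r$.
Then there are $b_1,b_2,b_3\in\cH$, whose periods form a basis of $\Z^3$, such that $p+\theta b_j/Q\in\cC_\gamma$ for each $j$.
\end{proposition}

\head{Comparison}
For a cell as in Proposition~\ref{prop:thick}, put
\[
\Delta=\Big\{\sum t_jb_j/Q:\ 0\le t_j<1\Big\}.
\]
Adding $\Delta$ to the slices of $\cC_\gamma$ over the points $l/Q$ gives disjoint sets of total volume $\mu_Q(\cC_\gamma)$.
By convexity $p+\frac\theta3\Delta\subset\cC_\gamma$.
Thus $\cC_\gamma+\Delta$ lies in a translate of $(1+3/\theta)\cC_\gamma$, and
\begin{equation}\label{eq:compare}
\mu_Q(\cC_\gamma)\le C\Vol\cC_\gamma.
\end{equation}

Suppose instead that $w_\gamma(p)>r$.
The band crosses the edges of $\Sigma/\Z^3$ in disjoint intervals of height more than $r$, because no nonzero translation preserves a closed contour.
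So $\gamma$ has at most $C/r$ edges.
For fixed $r$ there are finitely many such itineraries, and for them \eqref{eq:compare} holds for large $Q$ by weak convergence.

\head{Conclusion}
Fix $r$ and take $Q$ large.
Every $L$-dense $p\in\cO_r$ with $Qp$ good has a new band, and so lies in a cell satisfying \eqref{eq:compare}.
A parameter lies in at most $C$ cells, because it has boundedly many bands.
Summing \eqref{eq:compare} and using \eqref{eq:equi},
\[
\Vol\bigcup_\gamma\cC_\gamma\ \ge\ C^{-1}\Vol\cO'_r .
\]
The constant is independent of $r$, and the set of parameters with a new band is a cone.
This proves Theorem~\ref{thm:density}. \qed

\section{Thickening}\label{sec:thick}

We prove Proposition~\ref{prop:thick}.
Throughout, $H$ is a good parameter with period $l$.
The triangulations realizing the parameters in $\cK$ have uniformly bounded geometry.
Let $Y_k$ be the set of points where the edges of $\cT$ meet the plane $\Pi_k$, and put $Y=\bigcup_kY_k$.

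\subsection{Spanning trees}

The next proposition supplies deformations of $H$ with integral periods which are nearly constant along contours, however long the contours are.

\begin{proposition}\label{prop:trees}
There is a basis $m_1,m_2,l$ of $\Z^3$ with the following property.
For $m\in\{m_1,m_2\}$ there is a real function $F$, defined on $Y$ and on the vertices of $\cT$, such that:
\begin{enumerate}
\item $F(x+\lambda)=F(x)+m\cdot\lambda$ for $\lambda\in\Z^3$;
\item $|F(x)-F(x')|\le C\big(1+|x-x'|+|H(x)-H(x')|\big)$;
\item $F$ is constant on each closed contour in $\Pi_k$, and varies by at most $C$ along any one period of a non-closed contour in $\Pi_k$.
\end{enumerate}
The constant is independent of $H$.
In the symmetric case $F$ can be taken odd.
\end{proposition}

\begin{proof}
The triangles of $\cT$ cut $\Pi_k$ in a graph with vertex set $Y_k$, whose faces are convex polygons.
Two vertices at distance $R$ are joined by a path of at most $C(1+R)$ edges.
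Let $G_k$ be the quotient graph in the torus $\Pi_k/\Lambda$.
Its edges are labeled by triangles of $\cT/\Lambda$.

\emph{Step 1: the trees.}
Order the finitely many $\Z^3$-orbits of triangles, putting those in $\Sigma$ first.
Within an orbit, order the triangles of $\cT/\Lambda$ by height.
This total order is invariant under translation.
Let $T_k$ be the spanning tree of $G_k$ given by Kruskal's rule \cite{Kru}: go through the edges in order, and keep an edge unless its endpoints are joined by earlier edges.
A vector $u\in\Z^3$ with $l\cdot u=1$ carries $T_k$ to $T_{k+M}$.
The contours give disjoint cycles in $G_k$ and their edges come first.
So $T_k$ contains all but one edge of each of these cycles.

The lifts of $T_k$ to $\Pi_k$ are permuted simply transitively by $\Lambda$.
Hence there is a $\Lambda$-equivariant map $\tau_k:Y_k\to\Lambda$ which is constant on each lift.
It is unique up to an additive constant.

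\emph{Step 2: a basis.}
Contract $T_0$ to a point.
The other edges of $G_0$ become simple loops on a torus, meeting only at the base point.
Their classes generate $\Lambda$, and their pairwise intersection numbers are $0$ or $\pm1$.
So two of the classes form a basis $v_1,v_2$ of $\Lambda$, in which all the others have coordinates $0$ or $\pm1$.
Let $\|\cdot\|$ be the maximum norm in this basis.
Then $\tau_0$ changes by norm at most $1$ along every edge.

\emph{Step 3: consecutive trees.}
Call a triangle \emph{common} if it meets $\Pi_k$ and has no vertex between $\Pi_k$ and $\Pi_{k+1}$.
It then crosses both planes in the same two sides.
The common triangles thus form a subgraph $G'$ of both $G_k$ and $G_{k+1}$.
Modulo $\Lambda$, each orbit of vertices has at most one member between the two planes.
So $G'$ omits at most $C_1$ edges of either graph, with $C_1$ depending only on $\cT$.

Let $T'$ be the forest given by Kruskal's rule in $G'$.
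An edge rejected in $G'$ is also rejected in the larger graphs, so $T'$ contains $T_k\cap G'$ and $T_{k+1}\cap G'$.
As $T'$ is a forest in $G_k$, counting edges gives
\[
|T'|\le|T_k|\le|T_k\cap G'|+C_1.
\]
Therefore all but $2C_1$ edges of $T_{k+1}$ are common edges belonging to $T_k$.

\emph{Step 4: consecutive labelings.}
Choose maps $\pi:Y_{k+1}\to Y_k$ which commute with $\Z^3$, move points a bounded distance, and keep a point on its edge of $\cT$ whenever that edge meets $\Pi_k$.
Suppose that $\tau_k$ changes by a bounded amount along each edge.
Then so does $\tau_k\circ\pi$.
Moreover, by Step 3, $\tau_k\circ\pi$ is constant along all but $2C_1$ edges of any lift of $T_{k+1}$.
Its oscillation on that lift is therefore bounded.
By equivariance we may normalize $\tau_{k+1}$ so that
\begin{equation}\label{eq:step}
\|\tau_{k+1}-\tau_k\circ\pi\|\le C\quad\text{on }Y_{k+1}.
\end{equation}
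In particular $\tau_{k+1}$ also changes by a bounded amount along each edge.

Repeat this $M$ times, starting from $k=0$.
The difference $\tau_M(y+u)-\tau_0(y)$ is a constant in $\Lambda$.
Subtracting it from $u$, we may assume that it is zero.
Define the remaining labelings by $\tau_{k+M}(y+u)=\tau_k(y)$.
The bounds then hold uniformly in $k$.

\emph{Step 5: the functions.}
Let $m_1,m_2,l$ be the basis dual to $v_1,v_2,u$, and set $F=m\cdot\tau_k$ on $Y_k$.
Property (1) holds by construction.
Property (3) follows from Step 1 and the bound along edges.
For (2), apply $\pi$ repeatedly to bring the two points into one plane, use \eqref{eq:step} at each step, and then join them by a path.
Extend $F$ equivariantly to each vertex $a$ by taking its value at a point of $Y$ at bounded distance whose height is within $1$ of $H(a)$.
In the symmetric case the family of planes is symmetric, and we replace $F(x)$ by $\frac12(F(x)-F(-x))$.
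\end{proof}

\subsection{Wavefronts}

The deformation by $F$ may leave the hyperplane $\cH$.
In view of \eqref{eq:new}, we can control this by showing that it creates no wide band out of nothing.

Let $\theta_0>0$ be small, and put $H'=H+\theta_0F$ on $Y$ and on the vertices.
By Proposition~\ref{prop:trees} we can take $\theta_0$ independent of $H$, so that $\theta_0F$ varies by at most $\frac14$ along one period of a contour, and
\begin{equation}\label{eq:quarter}
\theta_0|F(x)-F(x')|\le\tfrac14\big(1+|H(x)-H(x')|\big)
\end{equation}
whenever $x,x'$ lie in a common triangle.

\begin{lemma}[Wavefront Lemma]\label{lem:wave}
Suppose that $H'\in\cK$.
If $w_\gamma(H')\ge20$, then $w_\gamma(H)\ge\frac12w_\gamma(H')$.
\end{lemma}

\begin{proof}
Write $\gamma=(e_j)$ and $W'=w_\gamma(H')$, and let $z'$ be the middle height of this band of $H'$.
By \eqref{eq:quarter}, the values of $H'$ at consecutive points of $Y$ along an edge, endpoints included, differ by less than $1$.
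So there are points $y_j\in Y\cap e_j$ with $|H'(y_j)-z'|\le1$.

Follow the $H$-contour through $y_1$, in the direction of $\gamma$, for one period.
Along it we have $|H'-z'|\le\frac54$.
We claim that it follows $\gamma$.
In the triangle with sides $e_j,e_{j+1}$, the two endpoints of the third side both have $H'\ge z'+10$, or both have $H'\le z'-10$.
By \eqref{eq:quarter}, all points of $Y$ on that side satisfy $|H'-z'|>9$.
So the contour leaves through $e_{j+1}$, as claimed.
Again by \eqref{eq:quarter}, each endpoint $a$ of an edge crossed satisfies
\begin{equation}\label{eq:margin}
|H(a)-H(y_1)|\ge\tfrac45\big(\tfrac12W'-\tfrac32\big)\ge\tfrac14W'\ge5.
\end{equation}
If the contour is closed, its itinerary is $\gamma$ and the lemma follows.

Otherwise it has a period $v\in\Lambda\setminus\{0\}$, and $e_{1+k}=e_1+v$ for some $k$.
The points $y_{1+k}$ and $y_1+v$ lie on this edge, and their $H'$-values differ by at most $\frac94$.
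By \eqref{eq:quarter} their $H$-values differ by less than $4$.
By \eqref{eq:margin}, the contour through $y_{1+k}$ then crosses the same periodic sequence of edges as the contour through $y_1$.
Repeating the argument from $y_{1+k}$ gives $e_{1+2k}=e_1+2v$, and so on.
This contradicts the finiteness of $\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:thick}}

Put $W=w_\gamma(H)$, so that $\kappa\le W\le rQ$.
Note that $|l|$ is comparable to $Q$.
Take $b_3=H$, which works for all small $\theta$.
We construct $b=b_j$ with period $m=m_j$ for $j=1,2$.
Let $F$ be given by Proposition~\ref{prop:trees}; its restriction to the vertices is a parameter.

\head{The deformation is nearly radial}
Write $m=sl+m^\perp$ with $m^\perp\perp l$.
Properties (1) and (2), applied to large multiples of vectors in $\Lambda$, give $|m^\perp|\le C$.
Applied to $\lambda=l$ they give $|s|\le C$.
The function $\psi=F-sH$ has period $m^\perp$ and still satisfies (2).

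Let $a,a'$ belong to our fixed finite set of vertices.
Since $p$ is $L$-dense, there is $\lambda$ with $|\lambda|\le L$ and $|H(a'+\lambda)-H(a)|\le rQ$.
For large $Q$ we get
\[
|\psi(a')-\psi(a)|\le C(1+L+rQ)\le 2CrQ.
\]
In the symmetric case $\psi$ is odd, and otherwise we may add a constant to $F$.
Thus, as parameters,
\begin{equation}\label{eq:radial}
|F-sH|\le CrQ .
\end{equation}

\head{Returning to the hyperplane}
For small $\theta_0$ and $r$, the estimate \eqref{eq:radial} puts $H'=H+\theta_0F$ in $\cU$.
Since $\gamma$ is a widest new band of $H$, Lemma~\ref{lem:wave} shows that every new band of $H'$ has width at most $\max(20,2W)$.
There are boundedly many bands, and $W\geq\kappa$.
So \eqref{eq:new} and $\chi_*(H)=0$ give
\[
|\chi_*(F)|=\theta_0^{-1}|\chi_*(H')|\le CW .
\]
Fix a parameter $\xi$ with zero period and $\chi_*(\xi)=1$, for instance one supported on free saddles.
Set
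\[
b=F-\chi_*(F)\,\xi\in\cH.
\]
It has period $m$, and $|b(a)-F(a)|\le CW$ at every vertex.
As $W\le rQ$, the estimate \eqref{eq:radial} also holds for $b$.
Hence $p+\theta b/Q\in\cO_r'$ for a small $\theta$ independent of $r$ and $Q$.

\head{The band persists}
Since $M\ge4/\kappa$, some plane $\Pi_k$ meets the middle third of the band $\gamma$.
Let $z$ be its height, and let $F_0$ be the constant value of $F$ on the corresponding closed contour.
Every endpoint $a$ of an edge of $\gamma$ has $|H(a)-z|\ge W/3\ge\kappa/3$.
Property (2) now gives
\[
|b(a)-F_0|\le C\big(1+|H(a)-z|\big)+CW\le C'|H(a)-z|.
\]
For $\theta<1/C'$, the number $H(a)+\theta b(a)-(z+\theta F_0)$ has the same sign as $H(a)-z$.
So $w_\gamma(H+\theta b)>0$, and $p+\theta b/Q\in\cC_\gamma$. \qed

\end{document}
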